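\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{covlem}{Cover Lemma}
\newtheorem*{advlem}{Adversary Lemma}
\newtheorem*{shalem}{Shattering Lemma}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\mon}{\mathsf{mon}}
\newcommand{\cov}{\mathsf{cov}}
\newcommand{\diag}{\mathsf{diag}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Pre}{\mathcal{P}}

\title{Minimizing Monotone Circuits is Quasi-$\NP$-Hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Small monotone circuits are hard to find, even for a function whose value is known on every input. There is an $\varepsilon>0$ such that, for total monotone functions $F$,
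\begin{enumerate}[label=(\arabic*)]
\item given the \emph{entire truth table} of $F$, distinguishing monotone circuit size $s$ from $s^{1+\varepsilon}$ is $\NP$-hard under deterministic quasipolynomial-time reductions; and
\item unless $\NP=\mathsf{RP}$, monotone circuits of size $s$ cannot be PAC-learned in polynomial time by monotone circuits of size $s^{1+\varepsilon}$, even with \emph{membership queries}.
\end{enumerate}
The first result settles the monotone Minimum Circuit Size Problem up to quasipolynomial time. It is a circuit counterpart of the non-automatability theorems for Resolution (Atserias and M\"uller) and Cutting Planes (G\"o\"os, Koroth, Mertz, and Pitassi). Both results come from a new lifting theorem, which relates rectangle covers of an $n\times n$ matrix to monotone circuits for a total function of only $\log^{O(1)}n$ variables.
\end{abstract}

\tableofcontents

\section{Introduction}

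A small circuit, like a short refutation, is easy to verify: one compares it with the truth table of the function it should compute. Deciding whether such a circuit exists is the \emph{Minimum Circuit Size Problem} (MCSP)~\cite{KC00}, whose $\NP$-hardness is a long-standing question. We study this problem for monotone circuits.

\begin{quote}
\textbf{\emph{Monotone MCSP.}} Given the $2^N$-bit truth table of a monotone function $F\colon\{0,1\}^N\to\{0,1\}$ and a number $s$, decide whether $F$ has a monotone circuit of size at most $s$.
\end{quote}

\emph{Proofs.} The analogous questions for weak proof systems have been answered. Atserias and M\"uller~\cite{AM20} proved that the length of the shortest Resolution refutation is $\NP$-hard to approximate. G\"o\"os, Koroth, Mertz, and Pitassi~\cite{GKMP20} lifted this to Cutting Planes. Lower bounds for Cutting Planes usually come together with lower bounds for monotone circuits. Their argument is an exception: it uses a multi-party model and does not apply to circuits.

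\emph{Circuits.} Minimization from a truth table is known to be hard for DNFs (Masek; see~\cite{AHMPS08}), OR-AND-MOD circuits~\cite{HOS18}, constant-depth formulas (under randomized quasipolynomial-time reductions)~\cite{Ila20}, and formulas (under the Exponential-Time Hypothesis)~\cite{Ila21}. These models restrict depth or fan-out. Other results change the problem by allowing several outputs~\cite{ILO20}, partial functions~\cite{Hir22}, or oracle gates~\cite{HIR23}. For monotone circuits, Cavalar, de Rezende, Gray, and Santhanam~\cite{CRGS26} recently proved quasipolynomial time lower bounds, under the randomized Exponential-Time Hypothesis, for \emph{partial} functions given by labeled examples. They point to the hardness of Monotone MCSP as an open step towards the hardness of MCSP.

\paragraph{This work.} We prove hardness for total functions:
\begin{itemize}[leftmargin=16mm]
\item[(\S\ref{sec:min})] Monotone MCSP is $\NP$-hard under quasipolynomial-time reductions.
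\item[(\S\ref{sec:learn})] Properly learning monotone circuits with membership queries is $\NP$-hard.
\end{itemize}
Section~\ref{sec:overview} explains why totality is the main difficulty and how we deal with it.

\subsection{Monotone circuits}

A \emph{monotone circuit} is built from variables and constants using $\land$ and $\lor$ gates of fan-in two. Depth and fan-out are unrestricted. Its \emph{size} is the number of $\land$ and $\lor$ gates, and $\mon(F)$ is the least size of a monotone circuit computing $F$. Logarithms are in base two.

\subsection{Minimization result}\label{sec:min}

\begin{theorem}[Minimization]\label{thm:min}
There are an $\varepsilon>0$ and a deterministic algorithm that, on input a 3-CNF formula $\varphi$, runs in time $2^{\log^{O(1)}|\varphi|}$ and outputs a number $s\geq|\varphi|$ and the truth table of a total monotone function $F$ such that:
\begin{itemize}
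\item If $\varphi$ is \emph{satisfiable}, then $\mon(F)\leq s$.
\item If $\varphi$ is \emph{unsatisfiable}, then $\mon(F)>s^{1+\varepsilon}$.
\end{itemize}
\end{theorem}

Monotone MCSP lies in $\NP$. Hence it has a quasipolynomial-time algorithm \emph{if and only if} all of $\NP$ does. The same is true of approximating $\mon(F)$ within a factor $2^{N^{c}}$, for some $c>0$. We do not obtain a polynomial-time reduction: that would require $N=O(\log|\varphi|)$ variables, and our functions have $\log^{O(1)}|\varphi|$.

\subsection{Learning result}\label{sec:learn}

Writing down the truth table is the only superpolynomial step of our reduction. A learner reads only the entries it asks for, so here we get a polynomial-time reduction.

\begin{theorem}[Learning]\label{thm:learn}
There is an $\varepsilon>0$ such that, unless $\NP=\mathsf{RP}$, no randomized $\mathrm{poly}(s,N)$-time algorithm does the following. Given $s$, membership queries to an $N$-variate $F$ with $\mon(F)\leq s$, and labeled examples from an arbitrary distribution, it outputs with probability $2/3$ a monotone circuit of size at most $s^{1+\varepsilon}$ with error at most $1/4$.
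\end{theorem}

Feldman~\cite{Fel09} proved hardness of proper learning with membership queries for DNFs. Compared with the learning result of~\cite{CRGS26}, Theorem~\ref{thm:learn} has a weaker assumption and allows membership queries. Their result has a larger gap, and their target functions have small monotone formulas.

\section{Overview of proofs}\label{sec:overview}

Both theorems follow by applying a lifting theorem to a covering problem.

\paragraph{Limitations of existing methods.}
Dag-like lifting~\cite{GGKS20} turns an unsatisfiable formula into a partial monotone function, and turns a Resolution refutation into a circuit for it. This causes two problems. First, the function has at least as many variables as the formula has clauses, so its truth table is far too long. Second, different refutations compute different total extensions. The reduction must commit to one extension without knowing the $\NP$-witness. We need a function of very few variables that \emph{every} witness helps to compute \emph{exactly}.

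\subsection{Rectangle covers}

Call a relation $E\subseteq[n]\times[n]$ \emph{simple} if it contains the diagonal and comes with maps $A_h,B_h\colon[n]\to\{0,1\}^w$ for $h\in[\Delta]$, where $2\leq\Delta,w\leq\log^2n$, such that
\begin{equation}\label{eq:simple}
(i,j)\notin E\quad\Longleftrightarrow\quad A_h(i)=B_h(j)\text{ for some }h\in[\Delta].
\end{equation}
Define
\begin{align*}
\cov(E)&:=\text{least number of rectangles $I\times J$ whose union is $E$},\\
\diag(E)&:=n\,/\max\{|I\cap J|:I\times J\subseteq E\}.
\end{align*}
A cover must in particular cover the diagonal, so $\diag(E)\leq\cov(E)\leq n$. The following gap comes from the PCP theorem by standard techniques; see Appendix~\ref{app:cover}.

\begin{covlem}
There are an $\eta>0$ and a polynomial-time algorithm that on input a 3-CNF formula $\varphi$ outputs a simple $E\subseteq[n]\times[n]$ with $n\geq|\varphi|$ and a positive integer $K\leq n^{O(1)}$ such that:
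\begin{itemize}
\item If $\varphi$ is \emph{satisfiable}, then $\cov(E)\leq K$.
\item If $\varphi$ is \emph{unsatisfiable}, then $\diag(E)\geq n^{\eta}K$.
\end{itemize}
\end{covlem}

\subsection{Lifting covers}

\begin{theorem}[Cover lifting]\label{thm:lift}
Fix $\delta>0$. Given a simple $E\subseteq[n]\times[n]$ with $n$ large, one can construct in polynomial time a number $L\in[n,n^2]$ and a monotone circuit computing a function $F_E$ of $\log^{O(1)}n$ variables such that
\[
n^{-\delta}L^5\cdot\diag(E)~<~\mon(F_E)~\leq~n^{\delta}L^5\cdot\cov(E).
\]
The lower bound holds even for circuits that agree with $F_E$ with probability $2/3$ under a certain efficiently samplable distribution $\mathcal D_E$.
\end{theorem}

To deduce Theorem~\ref{thm:min}, pad $\varphi$ if it is short, and apply the Cover Lemma and then Theorem~\ref{thm:lift} with $\delta:=\eta/3$. Put $s:=\lceil n^\delta L^5K\rceil\leq n^{O(1)}$. If $\varphi$ is satisfiable, then $\mon(F_E)\leq s$. Otherwise $\mon(F_E)>sn^{\delta}/2\geq s^{1+\varepsilon}$ for a fixed $\varepsilon>0$. We get the truth table by evaluating the constructed circuit on all inputs.

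To deduce Theorem~\ref{thm:learn}, run the learner on $F_E$ and $\mathcal D_E$ for its allotted time, answering its queries with the constructed circuit. Accept if it returns a monotone circuit of size at most $s^{1+\varepsilon}$ that agrees with $F_E$ on $70\%$ of a large fresh sample. This gives $\NP\subseteq\mathsf{BPP}$, and hence $\NP=\mathsf{RP}$. It remains to prove Theorem~\ref{thm:lift}. We first describe the ideas informally.

\paragraph{Relays.}
Suppose a circuit has computed vectors $v_1,\ldots,v_n$ and must apply one $\lor$-linear map to $\bigvee_{i:(i,j)\in E}v_i$ for every $j$. It suffices to apply the map once per rectangle of a cover. Every cover gives the same result on every input, which is the property we wanted. We build such a map on vectors of length $L$ and call it a \emph{relay}. One application costs about $L^5$ gates, and computing its whole matrix costs about $L^6$. All other work costs about $L^5$ in total. A related use of covers appears in lower bounds for multi-output $\lor$-circuits computing Kronecker products~\cite{FGJ16}.

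\paragraph{Forcing many applications.}
Think of a circuit as a game between Alice, who holds a $1$-input, and Bob, who holds a $0$-input. They have labels $i$ and $j$. We would like them to remember a rectangle of $E$ while they pass through a relay. They could instead pass through with no memory and look at their labels afterwards. If $(i,j)\notin E$, they learn that $i\neq j$, which is cheap to remember. To defeat this we use $\log^2n$ parts with independent labels, arranged so that the players would have to remember an inequality in every part at once.

\paragraph{Relation to earlier techniques.}
The lower bound combines the approximation method~\cite{Raz85,AB87} with the top-down view of dag-like lifting~\cite{GGKS20}. It uses the spread lemma, as do~\cite{CKR22,LMMPZ22}. To keep the number of variables small, we index objects by Reed--Solomon codewords, as in~\cite{And85,HR00}, and we hide parities in Tseitin constraints on expanders~\cite{Urq87,BW01}. The new step is Claim~\ref{clm:switch}. At a gate that does not remember a rectangle of $E$, it lets us replace both players' labels while keeping everything else the gate knows.

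\section{Definitions}\label{sec:def}

Fix $E$ and put $\lambda:=\log n$. Let $C=C(\delta)$ be a large constant. Hidden constants below do not depend on $C$, and $n$ is large in terms of $C$. Let $q$ be a power of two in $[\lambda^C,2\lambda^C]$, and set
\[
k:=\lceil\lambda/\log q\rceil,\qquad L:=q^k\in[n,nq],\qquad t:=\lceil\lambda^2\rceil.
\]
Standard expander constructions~\cite{HLW06} give constants $d,\zeta>0$ and, for each large $m$, a connected graph $H$ on $[m]$ of maximum degree $d$ with this property: deleting at most $\zeta m$ vertices leaves a component with more than $m/2$ vertices. We call this component the \emph{giant}. Deleting fewer vertices can only enlarge it. Take $m:=\lceil48k/\zeta\rceil$. Note that $m=o(\lambda)$ and $m\leq q$.

\subsection{The network}

The network is a rooted tree of \emph{nodes} joined by \emph{wires}. Its top is a binary tree with $t$ outgoing \emph{entry} wires. Entry wire $\tau\in[t]$ leads to \emph{part} $\tau$, which begins with a node called the \emph{fork}. Two \emph{arms} hang from the fork. Each has the form
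\[
\boxed{\text{fork}}\xrightarrow{\ \text{upper wire}\ }\boxed{\text{relay}}\xrightarrow{\ \text{lower wire}\ }\boxed{\text{buffer}}\xrightarrow{\ \text{outlet wire}\ }\boxed{\text{exit tree}}.
\]
The relay and the buffer are single nodes. The exit tree is a binary tree with $\Delta$ dangling \emph{exit} wires. We attach further nodes, called \emph{checks}: $\lceil\lambda\rceil$ to each entry wire and $w$ to each exit wire. A check is adjacent only to its own wire. Thus every node is adjacent to at most three wires.

A \emph{flow} assigns a value $f(e)\in\F_2$ to each wire. Each node $\gamma$ has the equation
\begin{equation}\label{eq:node}
\textstyle\sum_{e\text{ adjacent to }\gamma}f(e)=c_\gamma,
\end{equation}
where $c_\gamma=1$ for the root and $c_\gamma=0$ otherwise. In particular, a check says that its wire is $0$.

\paragraph{Labels.}
A \emph{labeling} $\Lambda$ for Alice chooses a label $j\in[n]$ for each part, and for each of its two arms a label $i\in[n]$ with $(i,j)\in E$. Bob has labels $\beta\in[n]^t$. Each player gives one bit to every node.
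\begin{itemize}
\item On the checks of entry wire $\tau$, Alice spells out that part's label $j$ in binary, and Bob spells out $\beta_\tau$.
\item On the checks of exit $h$ of an arm in part $\tau$, Alice spells out $A_h(i)$ for that arm's label $i$, and Bob spells out $B_h(\beta_\tau)$.
\item To all other nodes Alice gives $0$ and Bob gives $1$.
\end{itemize}
A node is \emph{active} if its two bits differ.

\begin{fact}\label{fact:unsat}
For every $\Lambda$ and $\beta$, no flow satisfies all active nodes.
\end{fact}
\begin{proof}
Such a flow would equal $1$ along a path from the root to some exit $h$ in some part $\tau$. No check on this path can be active. So Alice's labels on the path satisfy $j=\beta_\tau$ and $A_h(i)=B_h(\beta_\tau)$. By~\eqref{eq:simple}, this contradicts $(i,j)\in E$.
\end{proof}

\subsection{Blocks}

Each wire and each node is a \emph{block}. A \emph{site} is a pair consisting of a block and a position $a\in[m]$. There are $O(t\Delta wm+t\lambda m)\leq\lambda^7$ sites. Sites take values in $\Sigma:=\{0,1\}^{d+3}$. A wire site uses one of these bits. A node site $(\gamma,a)$ uses one bit for each wire adjacent to $\gamma$ and one for each edge of $H$ at $a$. Node $\gamma$ \emph{owns} the following \emph{local constraints}, each on at most two sites.
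\begin{itemize}
\item \emph{Port.} The bit of $(\gamma,a)$ for wire $e$ equals the bit of $(e,a)$.
\item \emph{Edge.} Sites $(\gamma,a)$ and $(\gamma,a')$ have the same bit for the edge $aa'$ of $H$.
\item \emph{Parity.} The bits used by $(\gamma,a)$ sum in $\F_2$ to $c_\gamma$ if $a=1$, and to $0$ otherwise.
\end{itemize}
An assignment to all sites defines a flow: $f(e)$ is the sum of the $m$ bits in block $e$. The local constraints of $\gamma$ add up to equation~\eqref{eq:node}.

\paragraph{Pointers.}
Relays have \emph{dimension} $4k$, and all other blocks have dimension $k$. Identify $[m]$ with a subset of $\F_q$. A \emph{pointer} $x$ assigns an element of $\F_q$ to every site, so that on each block it is a polynomial of degree less than the block's dimension. A relay thus has $L^4$ possible codewords, and any other block has $L$.

A \emph{cell} is a pair consisting of a site and an element of $\F_q$. There are at most $q^2$ cells. A \emph{term} is a set of cells on distinct sites, and these sites form its \emph{domain}. We view pointers as terms.

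\subsection{The function}

There is a variable $u_{R,\xi,b}$ for every local constraint $R$, every term $\xi$ whose domain is the set of sites of $R$, and every bit $b$. This makes $\lambda^{O(C)}$ variables. For a labeling $\Lambda$ and a pointer $x$, define the input $u^+(\Lambda,x)$ by
\[
u_{R,\xi,b}=1\quad\Longleftrightarrow\quad\xi\subseteq x\ \text{ and $b$ is Alice's bit for the owner of $R$}.
\]
Our function is
\[
F_E(u)=1\quad\Longleftrightarrow\quad u\geq u^+(\Lambda,x)\ \text{ for some $\Lambda$ and $x$}.
\]

\paragraph{Test inputs.}
We identify $\alpha\in[n]^t$ with the labeling whose three labels in part $\tau$ all equal $\alpha_\tau$. This is a labeling because $E$ contains the diagonal. A \emph{table} $y$ assigns a value in $\Sigma$ to every cell. Define $u^-(\beta,y)$ by
\[
u_{R,\xi,b}=1\quad\Longleftrightarrow\quad\text{the values of $y$ on $\xi$ satisfy $R$, or $b$ is Bob's bit for the owner of $R$}.
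\]
If $u^-(\beta,y)\geq u^+(\Lambda,x)$, then the values of $y$ on $x$ satisfy all local constraints of active nodes. Fact~\ref{fact:unsat} rules this out, so $F_E(u^-(\beta,y))=0$. The distribution $\mathcal D_E$ is the equal mixture of $u^+(\alpha,x)$ and $u^-(\beta,y)$ for uniform $\alpha,x,\beta,y$.

\subsection{Cost}

For a set $T$ of sites, let $T_B\subseteq[m]$ be its set of positions in block $B$, and define
\[
\cost(T):=\textstyle\sum_B\min(|T_B|,\dim B).
\]
The cost of a term is that of its domain. By polynomial interpolation, every term $\kappa$ satisfies
\begin{equation}\label{eq:cost}
\Pr_x[\kappa\subseteq x]\leq q^{-\cost(\kappa)}\leq q^{-|\kappa|k/m}.
\end{equation}
A set of sites, or a term, is \emph{light} if its cost is less than $6k$. It then has size at most $W:=6m$. A block $B$ is \emph{open} in $T$ if $|T_B|\geq4k$. If a relay is open in a light set, then at most one other block is open, and that block is not a relay. A \emph{$\tau$-peak} is a light set in which a relay of part $\tau$ and one other block are open. Its cost is at least $5k$.

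Call a quantity \emph{modest} if it is at most $\lambda^{O(W)}$. Since $W=O(\lambda/(C\log\lambda))$, a modest quantity is at most $n^{O(1/C)}$. Also $q^W\leq n^{O(1)}$.

\section{Cover lifting}\label{sec:lift}

In this section we prove Theorem~\ref{thm:lift}.

\paragraph{Upper bound.}
Let $E=\bigcup_{c\in[K]}I_c\times J_c$ with $K\leq n$. We use dynamic programming, from the exits to the root. For a wire $e$ and a codeword $v$ for $e$, compute whether the blocks below $e$, including its checks, can be given codewords and labels that make all their required variables $1$. Below a relay we do this separately for each arm label $i$. On upper and entry wires we do it for each part label $j$, and after the entry wire we take the $\lor$ over $j$.

A node other than a relay is handled by trying all of the at most $L^4$ choices of codewords for it and its wires. Over all labels this takes $O(mnL^4)\leq O(mL^5)$ gates.

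Consider a relay. Let $G(v,i)$ be the value already computed on its lower wire. For a relay codeword $z$, let $P(z,v)$ be the conjunction of the variables for its parity, edge, and lower port constraints. Let $Q(v',z)$ be the conjunction for its upper port constraints. The value needed on the upper wire, for codeword $v'$ and label $j$, is
\[
\bigvee_{i:(i,j)\in E}\ \bigvee_{z,v}Q(v',z)\land P(z,v)\land G(v,i)
=\bigvee_{c:j\in J_c}\ \bigvee_z\Big(Q(v',z)\land\bigvee_v\Big(P(z,v)\land\bigvee_{i\in I_c}G(v,i)\Big)\Big).
\]
This identity holds on all inputs. Evaluating the right side from the inside out, for all $v'$ and $j$, takes $O((m+K)L^5)$ gates. The whole circuit therefore has size $\lambda^{O(1)}KL^5\leq n^\delta KL^5$. Taking the cover of $E$ by its $n$ rows gives a circuit for $F_E$ that can be constructed in polynomial time.

\paragraph{Lower bound.}
Suppose that a monotone circuit of size
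\[
S\leq n^{-\delta}L^5\diag(E)
\]
agrees with $F_E$ with probability $2/3$ under $\mathcal D_E$. It then accepts at least a third of the inputs $u^+(\alpha,x)$ and rejects at least a third of the inputs $u^-(\beta,y)$. Counting variables and constants as gates, it has at most $n^7$ gates. We will reach a contradiction by walking from its output down to an input.

\subsection{Tools}

A \emph{pattern} is a map $\sigma\colon T\to\Sigma$ on a light set $T$. The first lemma contains everything we need about the network. We prove it in Section~\ref{sec:adv}.

\begin{advlem}
For each pair $\alpha,\beta\in[n]^t$ there is a class of \emph{legal} patterns with the following properties.
\begin{enumerate}[label=(\alph*)]
\item \emph{Safety.} A legal pattern on $T$ satisfies every local constraint that has all its sites in $T$ and an active owner.
\item \emph{Start.} If $\alpha$ and $\beta$ agree in some coordinate, every light set carries a legal pattern.
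\item \emph{Forgetting.} Restrictions of legal patterns are legal.
\item \emph{Extension.} Let $\sigma$ be legal on $T$, and let $T'\supseteq T$ be light. Then $\sigma$ has an extension $\sigma'$ to $T'$ for which one of the following holds.
\begin{itemize}
\item \emph{Ordinary case:} $\sigma'$ is legal for $(\alpha,\beta)$.
\item \emph{Peak case:} $T'$ is a $\tau$-peak with $\alpha_\tau=\beta_\tau$, and $\sigma'$ is legal for every escape.
\end{itemize}
\end{enumerate}
Here an \emph{escape} is a pair $(\alpha',\beta')$ such that $(\alpha'_\tau,\beta'_\tau)\notin E$, the vectors $\alpha'$ and $\beta'$ agree in some coordinate other than $\tau$, and every check that meets $T'$ gets the same two bits as under $(\alpha,\beta)$.
\end{advlem}

A set $Y$ of tables \emph{shatters} a set of cells if every assignment to those cells occurs in $Y$. A random set $\mathbf X$ is \emph{$r$-spread} if $\Pr[Z\subseteq\mathbf X]\leq r^{-|Z|}$ for all $Z$. A \emph{$p$-random} set contains each element independently with probability $p$. The next lemma is proved in Appendix~\ref{app:shatter}.

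\begin{shalem}
For $0<\rho\leq1/2$ there are $r=O(\log(W/\rho))$ and $p=\Omega(1/\log(1/\rho))$ such that every set $Y$ of tables of density at least $\rho$ satisfies the following.
\begin{enumerate}[label=(\alph*)]
\item If $\mathbf X$ is an $r$-spread random set of at most $W$ cells, then $Y$ shatters some outcome of $\mathbf X$.
\item $Y$ shatters a $p$-random set of cells with probability at least $1/2$.
\end{enumerate}
\end{shalem}

\begin{fact}\label{fact:agree}
If the densities of $\mathcal A,\mathcal B\subseteq[n]^{t'}$ have product greater than $4^{-t'}$, then some $\alpha\in\mathcal A$ and $\beta\in\mathcal B$ agree in a coordinate.
\end{fact}
\begin{proof}
Otherwise the two projections to each coordinate are disjoint, and their densities have product at most $1/4$.
\end{proof}

\subsection{Cleaning Bob's tables}

Set $\rho:=\big(24n^7(q^2|\Sigma|+1)^W\big)^{-1}\geq n^{-O(1)}$. Take $r=O(\lambda)$ and $p=\Omega(1/\lambda)$ from the Shattering Lemma.

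For each $\beta$ we keep a set $\mathcal Y(\beta)$ of tables, initially all of them. For a gate $g$, a light term $\kappa$, and a pattern $\sigma$ on its domain, let
\[
Y(g,\beta,\kappa,\sigma):=\{y\in\mathcal Y(\beta):\ g(u^-(\beta,y))=0\text{ and $y$ has the values $\sigma$ on $\kappa$}\}.
\]
While one of these sets is nonempty and has density less than $\rho$ among all tables, delete it from $\mathcal Y(\beta)$. For a given $\beta$, each triple $(g,\kappa,\sigma)$ causes at most one deletion. So at most $1/24$ of the tables are deleted. From now on the sets $\mathcal Y(\beta)$ are fixed, and every nonempty $Y(g,\beta,\kappa,\sigma)$ has density at least $\rho$.

Let $U$ be a set of cells and $\sigma$ a pattern on $T$. A table $y$ \emph{copies $\sigma$ on $U$} if every cell of $U$ whose site lies in $T$ has the value that $\sigma$ gives to this site. Such a table has the values $\sigma$ on \emph{every} term $\kappa'\subseteq U$ with domain $T$.

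\begin{claim}\label{clm:capture}
There is a family $\mathcal U$ of modestly many sets of cells with the following property. Whenever $Y(g,\beta,\kappa,\sigma)$ is nonempty, there is a $U\in\mathcal U$ such that $\kappa\subseteq U$ and some table in $Y(g,\beta,\kappa,\sigma)$ copies $\sigma$ on $U$.
\end{claim}
\begin{proof}
It suffices that $\kappa\subseteq U$ and that $Y(g,\beta,\kappa,\sigma)$ shatters $U\smallsetminus\kappa$. For a $p$-random $U$ these events are independent, with probabilities at least $p^W$ and $1/2$. There are at most $n^{t+O(1)}$ tuples $(g,\beta,\kappa,\sigma)$. By a union bound, some $O(p^{-W}\lambda^3)$ samples serve all of them.
\end{proof}

\subsection{Approximators}

We define, for every gate $g$ and every $\alpha$, a family $\K_g(\alpha)$ of light terms, called \emph{kernels}. Along the way we \emph{discard} some terms and \emph{kill} some vectors $\beta$. Initially all $\beta$ are \emph{alive}.

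For the variable $u_{R,\xi,b}$, let $\K_g(\alpha):=\{\xi\}$ if $b$ is Alice's bit for the owner of $R$, and $\K_g(\alpha):=\emptyset$ otherwise. The constants $1$ and $0$ get the families $\{\emptyset\}$ and $\emptyset$. Process the other gates in topological order. For a gate $g$ with children $g_1,g_2$, do the following.

\paragraph{Step 1: Combine.}
If $g$ is an $\lor$ gate, take the terms in $\K_{g_1}(\alpha)\cup\K_{g_2}(\alpha)$. If it is an $\land$ gate, take all terms of the form $\kappa_1\cup\kappa_2$ with $\kappa_1\in\K_{g_1}(\alpha)$ and $\kappa_2\in\K_{g_2}(\alpha)$. Discard those that are not light. Call the resulting family $\Pre_g(\alpha)$.

\paragraph{Step 2: Examine the peaks.}
A \emph{profile} $\pi$ consists of a part $\tau$, a $\tau$-peak $T$, a pattern $\sigma$ on $T$, a set $U\in\mathcal U$, and a pair of bits for each check that meets $T$. The number of profiles is at most $(\lambda^7|\Sigma|+1)^W|\mathcal U|4^W$, which is modest. For each profile define:
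\begin{itemize}
\item $\mathcal A_\pi$ is the set of $\alpha$ that give Alice's prescribed bits and have a term $\kappa\in\Pre_g(\alpha)$ with domain $T$ and $\kappa\subseteq U$.
\item $\mathcal B_\pi$ is the set of $\beta$, alive before $g$ is processed, that give Bob's prescribed bits and have a table $y\in\mathcal Y(\beta)$ that copies $\sigma$ on $U$ and satisfies $g(u^-(\beta,y))=0$.
\item $I_\pi:=\{i:\Pr_\alpha[\alpha\in\mathcal A_\pi\mid\alpha_\tau=i]>2^{1-t}\}$ and $J_\pi:=\{j:\Pr_\beta[\beta\in\mathcal B_\pi\mid\beta_\tau=j]>2^{1-t}\}$.
\end{itemize}
Once all these sets are defined, do the following for every profile.
\begin{enumerate}[label=(\roman*)]
\item Kill every $\beta\in\mathcal B_\pi$ with $\beta_\tau\notin J_\pi$.
\item For every $\alpha\in\mathcal A_\pi$ with $\alpha_\tau\notin I_\pi$, discard all terms of $\Pre_g(\alpha)$ with domain $T$.
\item If $I_\pi\times J_\pi\subseteq E$, discard in the same way for every $\alpha$ with $\alpha_\tau\in I_\pi\cap J_\pi$.
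\end{enumerate}
Let $\Pre^*_g(\alpha)\subseteq\Pre_g(\alpha)$ consist of the terms that were not discarded.

\paragraph{Step 3: Pluck.}
Start with $\mathcal R:=\Pre^*_g(\alpha)$ and $\K_g(\alpha):=\emptyset$. While $\mathcal R$ is nonempty, choose a maximal set $\kappa$ contained in at least an $r^{-|\kappa|}$ fraction of the terms of $\mathcal R$. Add $\kappa$ to $\K_g(\alpha)$, and remove the terms containing it from $\mathcal R$.

By maximality, if $\kappa'$ is uniform among the terms removed in this round, then $\kappa'\smallsetminus\kappa$ is $r$-spread. Each round removes at least an $r^{-W}$ fraction of $\mathcal R$, and there are only $n^{O(1)}$ light terms. Hence $|\K_g(\alpha)|\leq O(r^W\lambda)$ at every gate. This is modest, and so is the number of terms formed in Step~1.

\subsection{Accounting for error}

Call $(\alpha,x)$ \emph{lost} if $x$ contains a term that was discarded for $\alpha$ at some gate. Every term of $\Pre_g^*(\alpha)$ contains a kernel. By induction over the gates,
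\begin{equation}\label{eq:cover}
\text{if $(\alpha,x)$ is not lost and $g(u^+(\alpha,x))=1$, then $x$ contains a member of $\K_g(\alpha)$.}
\end{equation}

\begin{claim}\label{clm:error}
Only an $o(1)$ fraction of the vectors $\beta$ are killed, and only an $o(1)$ fraction of the pairs $(\alpha,x)$ are lost.
\end{claim}
\begin{proof}
Each gate and profile kills at most a $2^{1-t}=n^{-\omega(1)}$ fraction of the $\beta$. This proves the first statement.

By~\eqref{eq:cost}, a term discarded in Step~1 lies in at most an $L^{-6}$ fraction of the pointers, and one discarded in Step~2 lies in at most an $L^{-5}$ fraction. For each gate and profile, rule~(ii) affects at most a $2^{1-t}$ fraction of the $\alpha$. Rule~(iii) affects at most a $1/\diag(E)$ fraction. Since $\diag(E)\leq n\leq L$, the lost fraction is at most
\[
S\cdot n^{O(1/C)}\cdot\Big(L^{-6}+\Big(2^{1-t}+\frac1{\diag(E)}\Big)L^{-5}\Big)
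\leq\frac{3S\,n^{O(1/C)}}{L^5\diag(E)}\leq3n^{O(1/C)-\delta}.
\]
This is $o(1)$ for large $C$.
\end{proof}

The purpose of Step~2 is that every surviving peak has an escape.

\begin{claim}[Switching labels]\label{clm:switch}
Let $\kappa\in\Pre^*_g(\alpha)$ have as its domain a $\tau$-peak $T$. Suppose that $\beta$ is alive after $g$ is processed, that $\alpha_\tau=\beta_\tau$, and that $Y(g,\beta,\kappa,\sigma)\neq\emptyset$. Then there are an escape $(\alpha',\beta')$ for $T$ and a term $\kappa'\in\Pre_g(\alpha')$ with domain $T$ such that $\beta'$ is alive before $g$ is processed and $Y(g,\beta',\kappa',\sigma)\neq\emptyset$.
\end{claim}
\begin{proof}
Take $U$ from Claim~\ref{clm:capture}. Let $\pi$ consist of $\tau,T,\sigma,U$ and the bits given by $(\alpha,\beta)$. Then $\alpha\in\mathcal A_\pi$ and $\beta\in\mathcal B_\pi$. Since $\beta$ and $\kappa$ survived rules~(i) and~(ii), we have $\alpha_\tau=\beta_\tau\in I_\pi\cap J_\pi$. Since $\kappa$ survived rule~(iii), there is a pair $(i,j)\in(I_\pi\times J_\pi)\smallsetminus E$.

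Consider the $\alpha'\in\mathcal A_\pi$ with $\alpha'_\tau=i$ and the $\beta'\in\mathcal B_\pi$ with $\beta'_\tau=j$. On the other $t-1$ coordinates, both sets have density greater than $2^{1-t}$. By Fact~\ref{fact:agree}, some such $\alpha'$ and $\beta'$ agree in a coordinate other than $\tau$. This pair is an escape. Membership in $\mathcal A_\pi$ supplies a term $\kappa'\subseteq U$ of $\Pre_g(\alpha')$ with domain $T$. Membership in $\mathcal B_\pi$ supplies a table that copies $\sigma$ on $U$, and this table lies in $Y(g,\beta',\kappa',\sigma)$.
\end{proof}

\subsection{The walk}

A \emph{state} at gate $g$ is a tuple $(\alpha,\beta,\kappa,\sigma)$ such that
\begin{itemize}
\item $\kappa\in\K_g(\alpha)$, and $\beta$ is alive after $g$ is processed;
\item $\sigma$ is a pattern on the domain of $\kappa$ that is legal for $(\alpha,\beta)$; and
\item $Y(g,\beta,\kappa,\sigma)\neq\emptyset$.
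\end{itemize}

\paragraph{The output has a state.}
Let $g$ be the output gate. By Claim~\ref{clm:error} and~\eqref{eq:cover}, for at least $1/4$ of the pairs $(\alpha,x)$ the pointer $x$ contains a member of $\K_g(\alpha)$. So for at least $1/8$ of the $\alpha$, this holds for at least $1/8$ of the pointers. On Bob's side, at least $1/3-1/24-o(1)\geq1/4$ of the $\beta$ are never killed and have $Y(g,\beta,\emptyset,\emptyset)\neq\emptyset$. By Fact~\ref{fact:agree} we can fix such an $\alpha$ and such a $\beta$ that agree in a coordinate.

Choose $x$ uniformly among the pointers that contain a member of $\K_g(\alpha)$, and let $\mathbf X$ be one such member. By~\eqref{eq:cost}, every nonempty $Z$ satisfies
\[
\Pr[Z\subseteq\mathbf X]\leq8q^{-|Z|k/m}\leq r^{-|Z|}.
\]
The last step uses $k/m=\Omega(1)$, $r=O(\lambda)$, and $q\geq\lambda^C$ with $C$ large. Thus $Y(g,\beta,\emptyset,\emptyset)$ shatters some $\kappa\in\K_g(\alpha)$. Part~(b) of the Adversary Lemma provides a legal $\sigma$ on its domain, and we have a state.

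\paragraph{A state passes to a child.}
Let $(\alpha,\beta,\kappa,\sigma)$ be a state at an $\land$ or $\lor$ gate $g$. By Step~3 and the Shattering Lemma, there is a $\kappa'\in\Pre^*_g(\alpha)$ containing $\kappa$ such that $Y(g,\beta,\kappa,\sigma)$ shatters $\kappa'\smallsetminus\kappa$. Extend $\sigma$ to a pattern $\sigma'$ on the domain of $\kappa'$, using part~(d) of the Adversary Lemma. Shattering gives $Y(g,\beta,\kappa',\sigma')\neq\emptyset$. In the peak case, replace $\alpha,\beta,\kappa'$ by the objects from Claim~\ref{clm:switch}, and keep $\sigma'$.

In either case we now have $\kappa'\in\Pre_g(\alpha)$, the pattern $\sigma'$ is legal for $(\alpha,\beta)$, the vector $\beta$ is alive before $g$ is processed, and there is a table $y\in Y(g,\beta,\kappa',\sigma')$. If $g$ is an $\lor$ gate, then $\kappa'$ is a kernel of one child, and that child rejects $u^-(\beta,y)$. If $g$ is an $\land$ gate, then some child rejects $u^-(\beta,y)$, and $\kappa'$ contains a kernel of that child. Restricting $\sigma'$ to this kernel gives a state at the child, by part~(c).

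\paragraph{No input has a state.}
The constant $0$ has no kernel, and the constant $1$ rejects nothing. Consider a state at a variable $u_{R,\xi,b}$. Then $\kappa=\xi$, and $b$ is Alice's bit for the owner of $R$. The variable is $0$ in $u^-(\beta,y)$ for some table with values $\sigma$ on $\xi$. So $\sigma$ violates $R$, and $b$ is not Bob's bit, which makes the owner active. This contradicts part~(a).

\medskip
These three statements are contradictory. This proves Theorem~\ref{thm:lift}, given the Adversary Lemma and the Shattering Lemma.

\section{Proof of Adversary Lemma}\label{sec:adv}

The adversary keeps an assignment to all sites that violates only one active local constraint, and keeps this violation out of sight.

\subsection{Moving the violation}

A \emph{layout} is an assignment to all sites that satisfies all port and edge constraints, with unused bits set to $0$. It is given by one bit for each wire site and one bit for each pair of a node and an edge of $H$. A position $a$ is a \emph{defect} of a node $\gamma$ if the parity constraint at $(\gamma,a)$ fails. The number of defects of $\gamma$ is odd exactly when the layout's flow violates $\gamma$. We use two operations.
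\begin{itemize}
\item \emph{Sliding.} Flip the edge bits of $\gamma$ along a path in $H$. This toggles the defects of $\gamma$ at the two ends and changes only the sites of $\gamma$ on the path.
\item \emph{Flipping.} Flip the bit of a wire site $(e,a)$. This flips $f(e)$ and toggles the defect at $a$ of each adjacent node. It changes only the sites at position $a$ in $e$ and its adjacent nodes.
\end{itemize}

A pattern $\sigma$ on $T$ \emph{realizes} a flow $f$ for $(\alpha,\beta)$ if the following hold.
\begin{enumerate}[label=(\arabic*)]
\item $f$ violates exactly one active node $\gamma$, and $\gamma$ is not open in $T$.
\item $\sigma$ extends to a layout with flow $f$ in which $\gamma$ has exactly one defect and no other active node has any. This defect lies in the giant of $H-T_\gamma$.
\end{enumerate}
Every restriction of $\sigma$ then realizes $f$ too. A wire is \emph{frozen} in $T$ if it or an adjacent node is open in $T$.

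\begin{claim}\label{clm:move}
Let $T\subseteq T'$ be light, and let $\sigma$ on $T$ realize $f$ for $(\alpha,\beta)$. Let $(\alpha',\beta')$ give the same bits as $(\alpha,\beta)$ to all checks that meet $T$. Let $f'$ agree with $f$ on the wires frozen in $T$. Suppose that $f'$ violates exactly one node active for $(\alpha',\beta')$, and that this node is not open in $T'$. Then some extension of $\sigma$ to $T'$ realizes $f'$ for $(\alpha',\beta')$.
\end{claim}
\begin{proof}
A block that is not open contributes at least a quarter of its number of sites to the cost. So a light set has fewer than $24k$ sites in blocks that are not open. Let $Z\subseteq[m]$ collect the positions of these sites, for both $T$ and $T'$. Then $|Z|\leq48k\leq\zeta m$. Choose $a$ in the giant of $H-Z$.

Take a layout witnessing that $\sigma$ realizes $f$, with violated node $\gamma$. Both $a$ and the defect of $\gamma$ lie in the giant of $H-T_\gamma$. Slide the defect to $a$ within this giant. A check that is active for $(\alpha',\beta')$ but not for $(\alpha,\beta)$ has no site in $T$; slide all its defects to $a$. Finally, flip $(e,a)$ for every wire with $f'(e)\neq f(e)$. These wires are not frozen and $a\notin Z$, so none of these operations changes a site of $T$.

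The new layout has flow $f'$, and no node active for $(\alpha',\beta')$ has a defect outside $a$. By parity, the only such node with a defect at $a$ is the node $\gamma'$ violated by $f'$. Since $T'_{\gamma'}\subseteq Z$, the position $a$ lies in the giant of $H-T'_{\gamma'}$. Restrict the layout to $T'$.
\end{proof}

\subsection{The strategy}

Call a pattern on $T$ \emph{legal} for $(\alpha,\beta)$ if it realizes a flow whose violated node lies in a part $\tau$ with $\alpha_\tau=\beta_\tau$ and is of one of two types.
\begin{itemize}
\item \emph{Type 1.} The node is a relay.
\item \emph{Type 2.} The node is a buffer. The relay above it is open in $T$, and the lower wire between them is not.
\end{itemize}
We verify (a)--(d). By Claim~\ref{clm:move}, for (c) and (d) it is enough to say how the flow changes.

\paragraph{(a) Safety.}
The only active local constraint that fails in the witnessing layout is a parity constraint at a site outside $T$.

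\paragraph{(b) Start.}
Let $\alpha_\tau=\beta_\tau$, so that no check on entry wire $\tau$ is active. One of the two relays of part $\tau$, say $\gamma$, is not open in $T$. Let $f$ be $1$ exactly on the path from the root to $\gamma$. The only active node it violates is $\gamma$. Take any layout with flow $f$, and slide all defects of all nodes to one position in the giant of $H-T_\gamma$. Its restriction to $T$ has Type~1.

\paragraph{(c) Forgetting.}
Restriction preserves Type~1, and it preserves Type~2 if the relay stays open. Suppose the pattern has Type~2 and the relay does not stay open. Then none of the relay, the lower wire, and the buffer is open in the smaller set, so the lower wire is not frozen. Flip it. This moves the violation to the relay and gives Type~1.

\paragraph{(d) Extension from Type 1.}
Let $\gamma$ be the violated relay. If it is not open in $T'$, keep the flow. Otherwise at most one other block is open in $T'$, and no relay is open in $T$.

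If neither upper wire of the part is frozen in $T$, flip both. The fork stays satisfied and the violation moves to the other relay, which is not open in $T'$. This is Type~1. If one of the upper wires is frozen, then the other open block is the fork or an upper wire. So the lower wire of $\gamma$ is not frozen in $T$, and neither this wire nor the buffer is open in $T'$. Flip the lower wire to obtain Type~2.

\paragraph{(d) Extension from Type 2.}
Let $\gamma$ be the open relay, in part $\tau$. If neither its lower wire nor its buffer is open in $T'$, keep the flow. Otherwise $T'$ is a $\tau$-peak whose open blocks are $\gamma$ and one of these two. Only $\gamma$ is open in $T$. We show that the peak case holds.

Since $\alpha_\tau=\beta_\tau$ and $E$ contains the diagonal, \eqref{eq:simple} shows that every exit of part $\tau$ has an active check. So the flow is $0$ on these exits, and hence on the outlet wire of this arm. The buffer is violated and $\gamma$ is satisfied, so the lower and upper wires of $\gamma$ both carry $1$. Flip the outlet wire, which is not frozen in $T$. The violation moves to the top node of the exit tree, which is not open in $T'$. Claim~\ref{clm:move} gives an extension $\sigma'$ to $T'$ that realizes this flow for $(\alpha,\beta)$. The wires frozen in $T'$ are among the upper, lower, and outlet wires of this arm, and all three now carry $1$.

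Let $(\alpha',\beta')$ be any escape, with $\alpha'_{\tau'}=\beta'_{\tau'}$ for some $\tau'\neq\tau$. By~\eqref{eq:simple} there is an $h$ with $A_h(\alpha'_\tau)=B_h(\beta'_\tau)$. So in both arms of part $\tau$, exit $h$ has no active check. Let $f'$ be $1$ exactly on two paths:
\begin{itemize}
\item the path that joins these two exits through the fork of part $\tau$; and
\item the path from the root to a relay of part $\tau'$.
\end{itemize}
The first path contains all wires frozen in $T'$. Entry wire $\tau$ carries $0$, and entry wire $\tau'$ has no active check. So the only active node violated by $f'$ is the chosen relay of part $\tau'$, and it is not open in $T'$. Apply Claim~\ref{clm:move} with both sets equal to $T'$. It shows that $\sigma'$ itself is legal, of Type~1, for $(\alpha',\beta')$. \qed

\appendix

\section{Proof of Shattering Lemma}\label{app:shatter}

We use two known results.
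\begin{itemize}
\item \emph{Pajor's lemma}~\cite{Paj85}. A set $Y\subseteq\{0,1\}^M$ shatters at least $|Y|$ subsets of $[M]$.
\item \emph{The spread lemma}~\cite{ALWZ21,Rao20,FKNP21,BCW21}. There is a constant $c$ such that the following holds for $0<p_0,\rho\leq1/2$. If $\mathbf X$ is an $r$-spread random set of size at most $W$, where $r\geq(c/p_0)\log(W/\rho)$, then a $p_0$-random set contains some outcome of $\mathbf X$ with probability greater than $1-\rho$.
\end{itemize}
View tables as bit strings. By Pajor's lemma, $Y$ shatters a uniformly random set of bits with probability at least $\rho$. The cells whose bits all lie in that set form a $p_0$-random set, where $p_0:=1/|\Sigma|$. So $Y$ shatters a $p_0$-random set of cells with probability at least $\rho$.

By the spread lemma, some set of cells is both shattered and contains an outcome of $\mathbf X$. Subsets of shattered sets are shattered, which proves~(a).

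For~(b) we follow Bollob\'as and Thomason~\cite{BT87}. Put $h:=\lceil\log(1/\rho)\rceil$ and $p:=p_0/h$. The union of $h$ independent $p$-random sets is $p'$-random for some $p'\leq p_0$. So it is shattered with probability at least $\rho$, and in that event all $h$ sets are shattered. Each is therefore shattered with probability at least $\rho^{1/h}\geq1/2$. \qed

\section{Proof of Cover Lemma}\label{app:cover}

We amplify a coloring gap by a derandomized graph product~\cite{AFWZ95}. We then take many copies of the diagonal, as in hardness proofs for biclique cover~\cite{CHHK14}.

\paragraph{Coloring.}
Gap 3-coloring is $\NP$-hard on bounded-degree graphs~\cite{Pet94,FHKS02}. That is, there are a constant $\eta_0>0$ and a polynomial-time map from $\varphi$ to a graph $G_0$ of bounded degree, with at least $|\varphi|$ vertices, such that the following holds. If $\varphi$ is satisfiable, $G_0$ is 3-colorable. Otherwise every 3-colorable induced subgraph omits at least an $\eta_0$ fraction of the vertices. (The usual statement says that every 3-coloring leaves a constant fraction of the edges monochromatic. It implies this one because degrees are bounded.)

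Let $G$ be the Cartesian product of $G_0$ with a triangle, and let $d_0=O(1)$ be its maximum degree. In the first case $G$ is 3-colorable. Independent sets of $G$ are proper partial 3-colorings of $G_0$, so in the second case they have density at most $(1-\eta_0)/3$.

\paragraph{Walks.}
Fix a regular constant-degree expander on $V(G)$ whose nontrivial normalized eigenvalues have absolute value at most $\eta_0/6$. Let $\Omega$ be the set of its walks $\omega$ with $D:=\lceil\log|V(G)|\rceil$ vertices $\omega_1,\ldots,\omega_D$. Then $|\Omega|=2^{O(D)}$. Two walks $\omega,\omega'$ \emph{conflict} if $\omega_l\omega'_l$ is an edge of $G$ for some $l$.

If $G$ is 3-colorable, color sequences partition $\Omega$ into $3^D$ conflict-free classes. In the other case, every coordinate projection of a conflict-free set is independent in $G$. We use the following bound~\cite[Theorem~3.11]{HLW06}: in an expander with eigenvalue bound $\nu$, a random walk visits $D$ prescribed sets of density at most $\mu$ in order with probability at most $(\mu+\nu)^{D-1}$. Hence every conflict-free set has density at most
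\[
\theta:=\big((1-\eta_0/2)/3\big)^{D-1}.
\]

Next we cover the pairs of distinct, nonconflicting walks. Choose independent uniformly random subsets $X\subseteq\Omega$ and $X_1,\ldots,X_D\subseteq V(G)$. The rectangle
\[
\{\omega\in X:\text{no $\omega_l$ has a $G$-neighbor in }X_l\}\times\{\omega'\notin X:\omega'_l\in X_l\text{ for all }l\}
\]
contains only such pairs. It contains each of them with probability at least $2^{-(d_0+1)D-2}$. By a union bound, these pairs form a union of $R$ rectangles, where $R=2^{O(D)}$ is the least power of two exceeding $2^{(d_0+1)D+3}\log|\Omega|$. The reduction needs only the number $R$, and does not construct the rectangles.

\paragraph{The relation.}
Identify $[n]$ with $\Omega\times\{0,1\}^{\log R}$, so that $n=2^{O(D)}$. Let $E$ relate $(\omega,c)$ to $(\omega',c')$ unless the two walks conflict, or $\omega=\omega'$ and $c\neq c'$. Put $K:=R(3^D+1)$.

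The relation contains the diagonal. A conflict means that, for some $l\in[D]$ and $e\in[d_0]$, the $e$-th neighbor of $\omega_l$ equals $\omega'_l$; here we pad neighbor lists with repetitions. The second exception means that $(\omega,c_e)=(\omega',1-c'_e)$ for some $e\leq\log R$. These are $O(\log n)$ equalities between words of $O(\log n)$ bits, so $E$ is simple.

Suppose $\varphi$ is satisfiable. The pairs of $E$ with $\omega\neq\omega'$ are covered by the $R$ rectangles above, with $c$ and $c'$ unrestricted. The remaining pairs form the diagonal. It is covered by the $R3^D$ rectangles $(\Omega'\times\{c\})^2\subseteq E$, where $\Omega'$ ranges over the color classes. So $\cov(E)\leq K$.

Suppose $\varphi$ is unsatisfiable, and let $I\times J\subseteq E$. Distinct elements of $I\cap J$ have distinct, nonconflicting walks. So $|I\cap J|\leq\theta|\Omega|$, and
\[
\diag(E)\geq R/\theta\geq(K/4)(1-\eta_0/2)^{-(D-1)}\geq n^\eta K
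\]
for a constant $\eta>0$, after padding $\varphi$ if it is short. \qed

\end{document}
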